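\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\def\P{\mathbb{P}}\def\E{\mathbb{E}}\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}
\def\bP{\mathbf{P}}\def\bE{\mathbf{E}}\def\e{\varepsilon}
\def\T{\mathcal{T}}\def\K{K_\infty}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{hyp}{Hypothesis}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}

\title{Unimodality of the speed of biased random walk\\ on a dense percolation cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The speed of a biased random walk on a supercritical percolation cluster is predicted to rise with the bias to a single maximum, and then to fall to zero at the critical bias. We prove this on $\Z^d$, $d\ge3$, for a bias along a coordinate axis and for all $p$ close enough to one. The result covers every value of the bias. We also show that the speed vanishes linearly at the critical bias, and that its maximum lies below the critical bias by $(1+o(1))\sqrt{1-p}/(2d-2)$ as $p\uparrow1$.

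For strong bias, the proof views the walk from the entrance of a trap, as Hammond \cite{H} did on trees. For bounded bias, it compares the walk with the walk on the full lattice, uniformly as the bias tends to zero.
\end{abstract}

\tableofcontents

\subsection*{Glossary of notation}
\begin{tabular}{ll}
$\e,\ b,\ D$ & $1-p$, $e^\lambda$ and $2d-2$\\
$h,\ T_n$ & height, and the hitting time of level $n$\\
$\tau$ & the reciprocal of the speed\\
$\P^0$ & the annealed law with the lower half-space open\\
$w(S),\ m_S,\ \Phi$ & probability and mass of a pocket, and the mean mass\\
$q_j,\ \Q_j$ & coefficients of $\Phi$, and the associated laws on pockets\\
$\T$ & the event that $0$ lies in the infinite cluster and in no pocket\\
$Y,\ J_j$ & rates of visit to the head of a trap\\
$L$ & an integer in $[1/\lambda,1/\lambda+2]$
\end{tabular}

\section{Introduction}

A field applied to a particle in a porous medium has two opposed effects. It drives the particle through open regions, and it holds the particle in dead ends. Barma and Dhar \cite{BD} argued that the first effect prevails for weak fields and the second for strong ones, so that the speed first rises and then falls; see also \cite{Dhar,DS}.

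The second effect is now well understood. On Galton--Watson trees with leaves, Lyons, Pemantle and Peres \cite{LPP} found the bias at which the speed vanishes. The traps responsible were analysed in \cite{BAFGH,BH,H}, and Hammond \cite{H} proposed that his way of viewing a trap should be useful for percolation in dimension at least three. For percolation, a regime of zero speed was found in \cite{BGP,Sz}, and the transition to it was shown to be sharp by Fribergh and Hammond \cite{FH}. They posed the problem of proving that the speed is unimodal below the transition \cite[Figure 3]{FH}. To our knowledge this has not been proved for any $p<1$. We prove it here at high density.

\begin{definition}
Let $\bP$ be bond percolation on $\Z^d$ with parameter $p=1-\e>p_c$, and let $\K$ be the infinite cluster. The height of $x$ is $h(x)=x\cdot e_1$, and level $n$ is the set $\{h=n\}$. Edges parallel to $e_1$ are axial, and the others are transverse. For $\lambda>0$ and $b=e^\lambda$, give each open edge $\{x,y\}$ the conductance $b^{h(x)+h(y)}$. Let $\pi(x)$ be the sum of the conductances at $x$, and let $P_x^\omega$ be the law of the random walk $X$ on this network started at $x$.
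\end{definition}

We use two known results. Almost surely on $\{0\in\K\}$, we have $h(X_k)\to\infty$ and $X_k/k\to v(\lambda)e_1$ for a constant $v(\lambda)\ge0$ \cite[Theorems 1.2 and 3.4]{Sz}. There is $\lambda_c\in(0,\infty)$ such that $v>0$ on $(0,\lambda_c)$ and $v=0$ on $(\lambda_c,\infty)$ \cite[Theorem 1.2]{FH}. Throughout, $D=2d-2$.

\begin{theorem}\label{main}
For each $d\ge3$ there is $p_0<1$ with the following property. If $p\in(p_0,1)$, there is $\lambda_*\in(0,\lambda_c)$ such that $v$ is strictly increasing on $(0,\lambda_*]$, strictly decreasing on $[\lambda_*,\lambda_c]$, and zero on $[\lambda_c,\infty)$. As $\e=1-p\downarrow0$,
\[
\lambda_c=(d-1)\log(1/\e)+O(\e),\qquad \lambda_c-\lambda_*\sim\frac{\sqrt\e}{D},
\]
and, uniformly in $u\in(0,1]$,
\begin{equation}\label{profile}
v(\lambda_c-u)\sim\frac{u}{u+\e^d/D}.
\end{equation}
\end{theorem}

An expansion in $\e$ at fixed $\lambda$ cannot give this result. The maximum lies close to $\lambda_c$, where the traps that matter have depth of order $\e^{-1/2}$, and traps of every depth matter between $\lambda_*$ and $\lambda_c$. At the other end, as $\lambda\downarrow0$, the walk meets an unbounded number of closed edges before it forgets its past.

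The main step describes $\tau=1/v$ and two of its derivatives for strong bias. Primes denote derivatives in $\lambda$. Constants $c,C>0$, and those implied by $O(\cdot)$, depend only on $d$ unless we say otherwise.

\begin{hyp}\label{strong}
We have $d\ge3$, $b\ge b_1$ and $\e^Db^2\le4$, where $b_1=b_1(d)$ is a large constant.
\end{hyp}

\begin{theorem}\label{expansion}
Under Hypothesis \ref{strong}, $\tau$ is finite precisely when $\Phi$ is. In that case $\tau$ is twice continuously differentiable, and
\begin{align*}
\tau&=1+O(\e+b^{-1})+\big(D^{-1}+O(b^{-c})\big)\Phi,\\
\tau'&=-Db^{-1}+O(\e b^{-1}+b^{-2})+\big(D^{-1}+O(b^{-c})\big)\Phi'+O(\Phi),\\
\tau''&=O(b^{-1})+\big(D^{-1}+O(b^{-c})\big)\Phi''+O(\Phi').
\end{align*}
\end{theorem}

Here $\Phi$ is the mean mass of a dead end, defined in Section \ref{s.pockets}. The remaining biases are covered by the next result.

\begin{prop}\label{bounded}
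Let $d\ge2$ and $\lambda_1<\infty$. If $\e$ is small enough, depending on $d$ and $\lambda_1$, then $v$ is positive and strictly increasing on $(0,\lambda_1]$.
\end{prop}

The rest of the introduction states the steps that lead to Theorem \ref{expansion}. Section \ref{s.route} proves them. Section \ref{s.compare} proves Proposition \ref{bounded} and then Theorem \ref{main}.

\subsection{Regeneration levels}

\begin{definition}
Let $T_n$ be the hitting time of level $n$. For a path with $h(X_k)\to\infty$, a regeneration level is a level that is visited exactly once. Let $H$ be the least positive regeneration level, and let $\mathcal R$ be the event that $0$ is a regeneration level. Let $\P^0$ be the annealed law of the walk from $0$ when all edges with an endpoint in $\{h<0\}$ are declared open. Set $\rho=\P^0(\mathcal R)$.
\end{definition}

\begin{lemma}\label{regen}
We have $\rho>0$ and $\tau=\E^0[T_H;\mathcal R]$.
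\end{lemma}

\subsection{Pockets and their mean mass}\label{s.pockets}

\begin{definition}
Suppose that $\{y,y+e_1\}$ is open, and that the open cluster $S$ of $y+e_1$ in $\{h>h(y)\}$ is finite and has no other vertex at level $h(y)+1$. We then call the subgraph $S$ a pocket, with head $y$ and neck $\{y,y+e_1\}$. A trap is a pocket whose head lies in $\K$ and in no pocket. A level is thin for $S$ if it contains exactly one vertex of $S$, and thick if it contains more.
\end{definition}

Let $w(S)$ be the probability that $S$ is the pocket with head $0$. Its mass is
\[
m_S=\sum_{z\in S}\pi(z)=\sum_{j\ge1}n_j(S)b^j .
\]
Here $n_1(S)=1$ accounts for the neck, and $n_j(S)$ for $j\ge2$ is twice the number of edges of $S$ with conductance $b^j$. Set
\[
q_j=\sum_Sw(S)n_j(S),\qquad \Q_j(S)=\frac{w(S)n_j(S)}{q_j},\qquad
\Phi(\lambda)=\sum_Sw(S)m_S=\sum_{j\ge1}q_jb^j .
\]
The probability measures $\Q_j$ do not depend on $\lambda$.

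\begin{prop}\label{mass}
Let $d\ge3$ and let $\e$ be small. There is $\lambda_\Phi=(d-1)\log(1/\e)+O(\e)$ such that $\Phi(\lambda)<\infty$ precisely when $u=\lambda_\Phi-\lambda>0$. For $i=0,1,2$,
\[
\Phi^{(i)}\le C\e b^{-1}(1+u^{-i-1}),\qquad\text{and}\qquad
\Phi^{(i)}=\big(1+O(\e+u)\big)\frac{i!\,\e^d}{u^{i+1}}\quad\text{if }u\le1.
\]
\end{prop}

\subsection{The walk viewed from the head of a trap}

We now place the head of a trap at the origin, and sum over the location $o$ of the last regeneration below it.

\begin{definition}
Consider a path started at $o$, where $h(o)<0$. Let $Z$ be its number of visits to $0$ if $h(o)$ is its greatest negative regeneration level, and let $Z=0$ otherwise. Set
\[
Y(\omega)=p^{-1}\sum_{o:\,h(o)<0}\omega(\{o-e_1,o\})\,E_o^\omega Z .
\]
Let $\T$ be the event that $0$ lies in $\K$ and in no pocket. Let $\omega_S$ be obtained from $\omega$ by closing every edge that touches $S$. Define
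\[
\tau_0=\bE[Y;\T],\qquad
J_j=\sum_S\Q_j(S)\,\bE\Big[\frac{Y}{\pi(0)}(\omega_S);\ \omega_S\in\T\Big].
\]
\end{definition}

\begin{prop}\label{decomp}
We have $\tau=\tau_0+\sum_{j\ge1}q_jb^jJ_j$.
\end{prop}

The divergence at $\lambda_c$ comes from the factors $q_jb^j$. In $J_j$ the trap acts only as an obstacle. The next result says that $\tau_0$ and $J_j$ remain smooth through the transition.

\begin{prop}\label{smooth}
Under Hypothesis \ref{strong}, $\tau_0$ and the $J_j$ are twice continuously differentiable, and:
\begin{enumerate}
\item $\tau_0=1+O(\e+b^{-1})$, $\ \tau_0'=-Db^{-1}+O(\e b^{-1}+b^{-2})$ and $\tau_0''=O(b^{-1})$;
\item $J_j+|J_j'|+|J_j''|\le C$ for all $j$, and $J_j=D^{-1}+O(b^{-c})$ for $j\ge j_0(d)$.
\end{enumerate}
\end{prop}

\subsection{The form of the constants in Theorem \ref{main}}

On the full lattice the speed is $v_0=(b-b^{-1})/(b+D+b^{-1})$, so the time per level is about $1+D/b$. A straight pocket of height $k$ needs $Dk+1$ closed edges and has mass about $2b^{2k-1}$. The walk escapes from its head through $D$ transverse edges. Traps therefore add about
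\[
\frac2D\sum_k\e^{Dk+1}b^{2k-1}\approx\frac{\e^d}{Du}
\]
to the time per level, where $u=\lambda_c-\lambda$. Near $\lambda_c$ we have $b^{-1}\approx\e^{d-1}$, so the two derivatives cancel when $u=\sqrt\e/D$.

\subsection{Earlier work, and what remains open}

Fribergh \cite{F} expanded the speed to first order in $\e$ at fixed bias. Berger, Gantert and Nagel \cite{BGN} proved that the speed among uniformly elliptic conductances increases with the bias when the disorder is small, and showed that it need not do so in general. For monotonicity on trees without leaves, see \cite{BFS,Sch}. None of these monotonicity results involves deep traps.

The view from the trap entrance comes from \cite{H}. Splitting a pocket at its thin levels is the counterpart of the renewal decomposition in \cite{BH,H}. For finite clusters, such decompositions are developed at high density in \cite{CG}, and for all $p>p_c$ in \cite{FH2}. We need only a Peierls estimate. In Section \ref{s.compare}, the spectral argument follows \cite{Sz,FH}, and the change of measure at scale $1/\lambda$ follows \cite{LR,GMP}. The covariance formula for the derivative is as in \cite{BGN}.

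We do not prove unimodality for $p$ far from one, for a bias off the axes, or for $d=2$. In the plane a wide trap costs no more per level than a narrow one, and Section \ref{s.route} fails.

\section{The route to Theorem \ref{expansion}}\label{s.route}

\subsection{Proofs of Lemma \ref{regen} and Proposition \ref{decomp}}

\noindent{\bf Proof of Lemma \ref{regen}.} This is the usual regeneration argument, which we recall in order to fix some terms. The \emph{attempt} at level $n\ge1$ is the path from time $T_n$ until its next visit to $\{h\le n\}$. It depends only on the edges inside $\{h\ge n\}$, which have not been inspected before $T_n$, and on the open edge just crossed. After translation it is thus independent of the past, and has the law of the attempt at level $0$ under $\P^0$.

An attempt \emph{fails} if it ends. Its \emph{span} is then $r$, where $n+r-1$ is the highest level it reached, and we make the next attempt at level $n+r$. By directional transience, an attempt that never ends marks a regeneration level.

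A transient walk has a last visit to level $0$. Opening the edge below the location of that visit changes the probability of the subsequent escape by a bounded factor. Hence $\rho>0$. It follows that the pieces of path between regeneration levels are independent, each with the law of the path up to $T_H$ under $\P^0(\cdot\mid\mathcal R)$. Regeneration levels have density $\rho$, so $\E^0[H\mid\mathcal R]=1/\rho$. The law of large numbers now gives $\tau=\rho\,\E^0[T_H\mid\mathcal R]$. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{decomp}.} On $\mathcal R$, the time $T_H$ is the total number of visits to those $x$ with $h(x)\ge1$ for which $(0,h(x))$ contains no regeneration level. The walk must leave any pocket that it visits, so the head of such a pocket has positive height. Pockets containing a given vertex are nested. Thus a visited vertex $x$ lies either in no pocket or in exactly one trap, and this does not depend on the edges touching $\{h<0\}$. Translating $x$ to the origin, we see that the vertices in no pocket contribute $\tau_0$.

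Suppose that $x$ lies in the trap with head $y$. The levels from $h(y)$ to $h(x)-1$ are visited twice, so the condition on $x$ is that $(0,h(y))$ contain no regeneration level. Neither this condition nor $\mathcal R$ changes if the excursions into the trap are erased. Translate $y$ to the origin, and condition on the pocket being $S$. The erased path is then the walk in $\omega_S$. Given that path, each visit to $0$ is followed by a time in $S$ of mean $m_S/\pi^{\omega_S}(0)$, by reversibility. Now sum over $S$ and expand $m_S$ in powers of $b$. \qed

\subsection{The geometry of pockets}\label{s.cutsets}

We first recall some facts about cutsets; see \cite{Timar}. Call two edges \emph{adjacent} if they lie on a common unit square. Let $G$ be $\Z^d$, or a slab of consecutive levels when $d\ge3$. Unit squares generate the cycles of $G$. Hence a set of edges that meets every square in an even number of edges is the edge boundary of a set of vertices.

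For a finite connected $K\subset G$, let $\Gamma(K)$ be the set of edges from $K$ to the infinite component of $G\setminus K$. This is a minimal cutset, so it is connected under adjacency. On each infinite lattice line of $G$ that meets $K$, it contains the two outermost edges leaving $K$. Consequently:
\begin{itemize}
\item as $K$ ranges over the sets containing a given vertex, $\Gamma(K)$ takes at most $C^s$ values of size $s$;
\item $\Gamma(K)$ has at least $D$ transverse edges in each level that meets $K$, and at least $2D-2$ in each level that contains two vertices of $K$.
\end{itemize}
The second count also holds for $\Gamma(K_1)\cup\Gamma(K_2)$ and the set $K_1\cup K_2$.

For a pocket $S$, every edge of $\Gamma(S)$ except the neck is closed. This includes one axial edge at the top of each column that meets $S$. Also $|S|\le|\Gamma(S)|^2$. Summing over pockets with head $0$ and height at least $n$, having at least $r$ thick levels and meeting at least $s$ columns, we get
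\begin{equation}\label{peierls}
\sum w(S)|S|^2\le(C\e)^{Dn+(D-2)r+s}.
\end{equation}
Note that $D-2\ge2$, since $d\ge3$.

If level $n+1\ge2$ is thin, then $S$ splits into a pocket $U$ of height $n$, a vertex $y$ in the top level of $U$, and a pocket $S'$ with head $y$. Any such triple can be joined up again. The only edge that touches both parts is $\{y,y+e_1\}$. Translating $S'$ to have head $0$, we find that
\begin{equation}\label{factor}
w(S)=\e^{-1}w(U)w(S'),\qquad m_S=m_U+b^{2n+1}+b^{2n}m_{S'}.
\end{equation}

\noindent{\bf Proof of Proposition \ref{mass}.} Call a pocket irreducible if only its first level is thin. Split each reducible pocket at its second thin level, and iterate. By (\ref{factor}), $\Phi=B\sum_{k\ge0}A^k$, where
\[
A=\sum_{U,y}\e^{-1}w(U)b^{2n},\qquad
B=\sum_Uw(U)m_U+\Big(\sum_{S}w(S)\Big)\sum_{U,y}\e^{-1}w(U)\big(m_U+b^{2n+1}\big).
\]
In these sums $U$ is irreducible, and $n$ is its height. Put $x=\e^Db^2$, and suppose that $x\le4$. The one-vertex pocket has $w=p\e^{D+1}$ and mass $b$. For $n\ge2$, apply (\ref{peierls}) with $r=n-1$ and $s=2$, together with $m_U\le2d|U|b^{2n}$. These terms contribute $O(\e^3x^2)$ to $A$, and $O(\e^Dx^2)=O(\e^{D+2}b)$ to the first sum in $B$. Therefore
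\[
A=x\big(1+O(\e)\big),\qquad B=\e^{D+1}b\,\big(1+x+O(\e)\big).
\]
The errors are rapidly convergent series in $b$, and remain $O(\e)$ after two differentiations. Let $\lambda_\Phi$ solve $A=1$. There $x=1+O(\e)$. Integrating $A'$ gives $1-A=(1+O(\e))(1-e^{-2u})$. Since $\e^{D+1}b=\e x/b=\e^dx^{1/2}$, the assertions follow by differentiating $B/(1-A)$. \qed

\medskip
Under each $\Q_j$, a pocket is nearly straight near its head. Let $\chi_N(S)$ be the number of thick levels in $[1,N]$, plus the greatest absolute value of a transverse coordinate on $S\cap\{h\le N\}$.

\begin{lemma}\label{tame}
For small $\e$, $r\ge1$ and $k=\lceil j/2\rceil$,
\[
\Q_j(\chi_N\ge r)\le C^N(C\e)^r\big(1+\e^{(k-N)^+-D}\big).
\]
\end{lemma}
\noindent{\bf Proof.} Suppose first that $(N,k]$ contains a thin level, and split $S$ at the first such level $n+1$. Then $n_j(S)\le2n_{j-2n}(S')$. By (\ref{peierls}), the possible pairs $(U,y)$ satisfy
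\[
\sum\e^{-1}w(U)\le(C\e)^{Dn+r+2(n-N)}.
\]
Taking $U$ to be straight in (\ref{factor}) shows that $q_j\ge(p\e^D)^nq_{j-2n}$. Summing over $n\ge N$, this case has $\Q_j$-probability at most $C^N(C\e)^r$.

Otherwise every level in $(N,k]$ is thick. By (\ref{peierls}), these pockets contribute at most $(C\e)^{Dk+1+r+2(k-N)^+}$ to $q_j$. A straight pocket of height $k$, with one transverse edge added at its top, shows that $q_j\ge p^{k+1}\e^{Dk+1+D}$. Take the ratio. \qed

\subsection{The walk outside a pocket}

For the rest of Section \ref{s.route}, we assume Hypothesis \ref{strong}, so that $\e\le Cb^{-2/D}$. Let $S$ be independent of $\omega$, and either empty or of law $\Q_j$. When $S$ is empty we also allow $\e=0$. The walk moves in $\omega_S$, and $\pi$, $Y$ and $\T$ refer to $\omega_S$. Probabilities are averaged over $S$ and $\omega$, and all bounds are uniform in $j$. Set
\[
\Lambda_N=\{x:|x_1|\le N,\ |x_i|\le16^N\text{ for }i\ge2\}.
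\]
We will gain factors $b^{-cN}$. Since $b_1$ is large, we can afford to lose factors $C^N$.

\begin{lemma}\label{three}
For the walk started at $o\in\Lambda_N$, each of these events has probability at most $b^{C-cN}$:
\begin{enumerate}
\item some transverse coordinate takes more than $16^{N-1}$ values before the walk leaves $\{|h|\le N\}$;
\item the walk descends by at least $N/3$ levels before it leaves $\Lambda_N$;
\item in the case $h(o)=-N$: $T_0<\infty$, and each level in $(-N,-N/2]$ is visited twice before $T_0$.
\end{enumerate}
\end{lemma}
\noindent{\bf Proof.} We may take $N$ large. By Lemma \ref{tame}, we may also fix $S$ with $\chi_{N+1}(S)\le N/12$. Put $\kappa=pb/(b+D+1)$, so that $\kappa\ge1/2$ and $1-\kappa\le Cb^{-2/D}$.

(1) Consider the first visit to a hyperplane $\{x_i=k\}$ with $i\ge2$ and $|k|>N$. The axial edges of this hyperplane have not been inspected, and up to level $N+1$ they do not touch $S$. So with conditional probability at least $\kappa^{2N+1}$, the walk runs straight to level $N+1$. The event thus has probability at most
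\[
d\big(1-\kappa^{2N+1}\big)^{16^{N-1}-2N-2}.
\]
If $N\le b^{1/D}$, the base is at most $Cb^{-1/D}$. Otherwise the expression is at most $d\exp(-c4^N)\le b^{-N}$.

(2) Let $r=\lceil N/3\rceil$ and $s=\lfloor r/2\rfloor$. It is enough to bound, for each $z\in\Lambda_N$, the probability that the walk from $z$ reaches level $h(z)-r$ within $\Lambda_N$. This requires the cluster of $z$ in $\{h\ge h(z)-s\}$ to reach level $h(z)-s$.

If this cluster is infinite, the resistance from $z$ to $\Lambda_N^c$ is at most $|\Lambda_N|b^{-2(h(z)-s)}$. The expected number of visits to $y$ is at most $\pi(y)$ times this resistance. So the quenched probability in question is at most $C^Nb^{1-r}$.

To bound the probability that the cluster is finite, reveal the edges downwards, one level at a time. When the cluster first enters a level, choose a vertex of entry before revealing the transverse edges there. If the level is not thick for $S$, it is a copy of $\Z^{d-1}$ with at most one vertex removed. As $d-1\ge2$, the Peierls argument shows that the chosen vertex lies in an infinite cluster of this level, except with probability $C\e$. Hence the cluster is finite and reaches level $h(z)-s$ with probability at most $(C\e)^{s-N/12}\le b^{-cN}$.

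(3) The walk does not see $S$ before $T_0$, so we may take $S$ empty. An attempt that fails with span $r$ does not begin with $r$ upward steps. If $r\ge2$, it also realizes event (1) or (2) with $N=r$. Its probability is therefore at most
\[
\min\{Crb^{-2/D},\,b^{C-cr}\}\le b^{-c'r}.
\]
On event (3), the attempts beginning at level $1-N$ fail until their spans total at least $\lfloor N/2\rfloor$. This has probability at most $\sum_{s\ge\lfloor N/2\rfloor}2^sb^{-c's}$. \qed

\medskip
Let $R_N$ be the effective resistance from $0$ to $\Lambda_N^c$. The next lemma shows that dead ends without a neck are too rare to delay the walk.

\begin{lemma}\label{resist}
We have $\bE[R_N^{1+1/D};\T]\le C^N$.
\end{lemma}
\noindent{\bf Proof.} On $\T$, let $k\ge0$ be least such that the cluster of $0$ in $\{h\ge-k\}$ leaves $\Lambda_N$. Then $R_N\le|\Lambda_N|b^{2k}$. Suppose that $k\ge1$. The cluster $K$ of $0$ in $\{h>-k\}$ lies in $\Lambda_N$, and meets every level of the slab $\Sigma=\{-k<h\le0\}$. If it had only one vertex at such a level $i$, then $K\cap\{h\ge i\}$ would be a pocket containing $0$. So it has at least two at each.

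The set $K\cap\Sigma$ is a union of open clusters of $\Sigma$, all of which meet level $0$. Let $K_1$ be one that reaches level $1-k$. Among the others let $K_2$ reach lowest, with $K_2=K_1$ if there are no others. Then $K_1\cup K_2$ has two vertices in every level of $\Sigma$. Taken in $\Sigma$, the set $\Gamma(K_1)\cup\Gamma(K_2)$ thus consists of at least $(2D-2)k\ge(D+2)k$ closed edges, none of which touches $S$. Summing over a vertex of each $K_i$ and over the cutsets, the value $k$ has probability at most $C^N(C\e)^{(D+2)k}$. Finally, $b^{2k(1+1/D)}\le C^k\e^{-(D+1)k}$. \qed

\subsection{Expanding the rate of visit by scale}

Fix $o$ with $h(o)<0$. For $n\ge0$, let $\sigma_n$ be the minimum of $T_n$ and the first positive time in $\{h\le h(o)\}$. It is almost surely finite. Let $I_n$ indicate that $\sigma_n=T_n$, and that every level in $(h(o),0)$ is visited twice before $T_n$. Let $Z_n$ be $I_n$ times the number of visits to $0$ before $\sigma_n$. Then $Z_0=0$, and $Z_n\to Z$ almost surely.

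The \emph{scale} of $X[0,\sigma_n]$ is the least $N$ for which this path lies in $\Lambda_N$. Define
\[
Y_N=p^{-1}\sum_{o}\sum_{n\ge1}\omega(\{o-e_1,o\})\,
E_o^{\omega_S}\big[Z_n-Z_{n-1};\ X[0,\sigma_n]\text{ has scale }N\big].
\]
Only the terms with $o\in\Lambda_N$ and $n\le N+1$ contribute. The function $Y_N$ depends only on the edges that touch $\Lambda_N$, and $|Y_N|\le C^N\pi(0)R_N$.

\begin{lemma}\label{scale}
On $\T$, $Y_N$ is a rational function of $b$. For $i=0,1,2$,
\[
\bE\big[\,|Y_N^{(i)}|/\pi(0);\T\big]\le C^N\min\{1,b^{C-cN}\}.
\]
Moreover $Y=\sum_NY_N$ almost surely on $\T$.
\end{lemma}
\noindent{\bf Proof.} Fix $o$ and $n$, and let $f$ be the corresponding quenched expectation. Write $Z_n-Z_{n-1}$ as a sum over a marked visit to $0$. Its coefficient is $I_n-I_{n-1}$ if the visit precedes $T_{n-1}$, and $I_n$ if not. Let $\mathcal N$ be the event that the scale is $N$ and that some coefficient is non-zero. Let $V$ be the number of visits to $0$ before the walk leaves $\Lambda_N$. We claim that
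\begin{equation}\label{deriv}
|f^{(i)}|\le C^NE_o^{\omega_S}[V;\mathcal N],\qquad i=0,1,2.
\end{equation}

As the walk moves, record whether it has left $\Lambda_{N-1}$, and whether each level has been visited never, once or more often. This record changes at most $CN$ times. Group the marked paths according to the steps at which it changes, and the place of the mark among these steps. The coefficient and the scale are constant on each group.

The total weight of a group is a sum of products of at most $CN$ factors. Each factor is a transition probability, or a Green function of the walk killed outside a subset of $\Lambda_N$. By the matrix-forest theorem, it is a ratio of two polynomials in $b$ with non-negative coefficients and degree at most $C^N$. The logarithm of such a polynomial has first and second $\lambda$-derivatives bounded by the degree and by its square. So the first two derivatives of the weight of a group are at most $C^N$ times that weight in absolute value. This gives (\ref{deriv}).

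Next, $\mathcal N$ implies one of the events of Lemma \ref{three} when $N\ge2$. On $\mathcal N$, the path visits $0$, and one of $I_{n-1}$ and $I_n$ equals one. The path also visits $\{h\le0\}$ during $[T_{n-1},\sigma_n]$. If it leaves $\Lambda_{N-1}$ sideways, event (1) occurs. If it reaches level $N$, then $n\ge N$, and event (2) occurs. Otherwise $h(o)=-N$. Then either event (3) occurs, or some level in $(-N,-N/2]$ receives its second visit after $T_0$, which gives event (2).

The variable $V$ is dominated by a geometric variable of mean $\pi(0)R_N$. H\"older's inequality and Lemmas \ref{three} and \ref{resist} therefore bound $\E[V/\pi(0);\mathcal N\cap\T]$ by $C^N\min\{1,b^{C-cN}\}$. Now sum over the at most $C^N$ pairs $(o,n)$. The same bound shows that the telescoping series converges absolutely, whence $Y=\sum_NY_N$. \qed

\subsection{Deriving Proposition \ref{smooth} and Theorem \ref{expansion}}

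\noindent{\bf Proof of Proposition \ref{smooth}.} We have $\pi(0)\le2db$, and the derivatives of $\log\pi(0)$ are bounded. So Lemma \ref{scale} gives the differentiability and the first assertion of (2). It also provides $N_0=N_0(d)$ such that replacing $Y$ by $\widehat Y=\sum_{N\le N_0}Y_N$ changes $\tau_0$, $J_j$ and their first two derivatives by at most $b^{-2}$.

(1) Take $S$ empty. Then $\bE[\widehat Y;\T]=\sum_\xi\bP(\xi,\T)\widehat Y(\xi)$, where $\xi$ ranges over the finitely many configurations of the edges touching $\Lambda_{N_0}$. Each $p\widehat Y(\xi)$ that contributes is a rational function of $b$ which does not involve $p$. Let $m$ be its degree at infinity. Its $\lambda$-derivatives are $O(b^m)$, and are $O(b^{-1})$ if $m\le0$.

We claim that if $m\ge1$, then $\xi$ has at least $D(m+1)/2+1$ closed edges. Let $e$ be an open edge at $0$ of greatest conductance $b^a$. Let $K$ be the cluster of $e$ among the open edges of conductance greater than $b^{a-m}$. Then $K\subset\Lambda_{N_0}$, because otherwise $\pi(0)R_{N_0}=O(b^{m-1})$. Since $0\in\K$, some open edge of conductance at most $b^{a-m}$ leaves $K$. Hence $K$ meets every level $i$ with $a-m<2i\le a+1$.

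The transverse edges leaving $K$ at these levels are closed, and so is an axial edge at the top of $K$. If $a$ is odd, there are $\lceil(m+1)/2\rceil$ such levels. If $a$ is even, there are $\lceil m/2\rceil$, and the highest contains both ends of $e$. That level has $D-2\ge D/2$ further closed edges. In both cases the claim follows.

By Hypothesis \ref{strong}, we thus have $\bP(\xi)b^m\le C\e/b$ when $m\ge1$. So every $\xi$ with a closed edge contributes $O(\e)$ to $\tau_0$, and $O(\e/b)$ to $\tau_0'$ and $\tau_0''$. For the fully open $\xi$, we have $\bP(\xi,\T)=1-O(\e)$, because $\T$ holds whenever $0$ lies in an infinite cluster of level $0$. The case $\e=0$ of the expansion shows that $p\widehat Y(\xi)$ and two of its derivatives agree with those of $1/v_0=1+D/b+O(b^{-2})$ to within $b^{-2}$. This proves (1).

(2) Let $j\ge j_0=2(N_0+1+D)$. By Lemma \ref{tame}, the following hold with probability $1-O(\e)$: the first $N_0+1$ levels of $S$ are straight; every edge of $\omega$ touching $\Lambda_{N_0}$ is open; and $\T$ occurs. By Lemma \ref{resist} and H\"older's inequality, the complement contributes $O(\e^c)$ to $\bE[\widehat Y/\pi(0);\T]$.

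On this event $\pi(0)=D+b^{-1}$, and $V$ has bounded moments. Except with probability $O(b^{-1})$, a walk in $\Lambda_{N_0}$ takes only upward steps, apart from one transverse step if it visits $0$. For such a path, $Z_n$ with $n\ge1$ equals one if $o=-e_1$, and zero otherwise. Thus $\widehat Y=1+O(b^{-c})$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{expansion}.} By Propositions \ref{decomp} and \ref{smooth}, $\tau$ and $\Phi$ are finite together. When they are, we may differentiate term by term. We have
\[
(b^jJ_j)'=b^j\big(jJ_j+O(1)\big),\qquad (b^jJ_j)''=b^j\big(j^2J_j+O(j)\big).
\]
Insert $J_j=D^{-1}+O(b^{-c})$ for $j\ge j_0$. The remaining terms are absorbed by the errors, since $\sum_{j<j_0}q_jb^j$ is at most $\Phi$, and also at most $C\Phi(\lambda-2)=O(\e)$. \qed

\section{Comparison with the walk on the full lattice}\label{s.compare}

We now prove Proposition \ref{bounded}. We work under $\P^0$, with $\lambda\le\lambda_1$ and $\e$ small, and constants may depend on $\lambda_1$. Let $L$ be an integer in $[1/\lambda,1/\lambda+2]$, let $q=\max\{20,d+1\}$, and write $B(r)=[-r,r]^d$.

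Let $\mu(x)$ be the mean change of height in a step from $x$. Set
\[
F(k)=\sum_{i<k}\big(\mu(X_i)-v_0\big),\qquad M(k)=h(X_k)-h(X_0)-v_0k-F(k).
\]
Only vertices with a closed edge contribute to $F$. The process $M$ is a quenched martingale. It is also the $\lambda$-derivative of the logarithm of the probability of the path. We will show that $F$ is small and that its correlation with $M$ is summable, uniformly in $\lambda$.

\begin{lemma}\label{slabs}
Let $U_j=T_{(j+1)L}-T_{jL}$, and let $M_j$ and $F_j$ be the increments of $M$ and $F$ over this interval. For small $\e$, all $\lambda\le\lambda_1$ and all $j\ge i\ge0$:
\begin{enumerate}
\item $\|U_j\|_4\le CL^2$ and $\|M_j\|_4+\|F_j\|_4\le CL$;
\item $\E^0M_j^2\ge cL^2$;
\item $\|F_j\|_2/L\to0$ as $\e\to0$, uniformly in $\lambda$ and $j$;
\item $|\E^0[M_iF_j]|\le CL^2(1+j-i)^{-2}$.
\end{enumerate}
\end{lemma}

The proof has two steps. Step 1 gives bounds whose constants are polynomial in $L$. Step 2 gives bounds at the correct scale, outside an event that is rare enough for Step 1 to handle.

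\subsection{Step 1: polynomial bounds}

A \emph{defect} is a component of the set of closed edges under the adjacency of Section \ref{s.cutsets}. A given edge lies in a defect of size at least $s$ with probability at most $(C\e)^s$.

\begin{lemma}\label{detour}
Suppose that all defects are finite. Let $\gamma$ be a lattice path between vertices $x$ and $y$ that lie in infinite clusters. Then $x$ and $y$ are joined by an open path, each of whose edges lies on $\gamma$ or is adjacent to a defect that shares an edge with $\gamma$.
\end{lemma}
\noindent{\bf Proof.} Let $G$ be the union of $\gamma$ and the squares that contain an edge of one of these defects. Consider the edges of $G$ that leave the open cluster of $x$ in $G$. They belong to these defects, so any square containing one of them lies in $G$. They therefore meet every square of $\Z^d$ evenly, and form the edge boundary of a finite set. If $y$ were not in the cluster, they would meet $\gamma$ an odd number of times. One of $x$ and $y$ would then lie in a finite set with closed boundary. \qed

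\medskip
Let $n^-\le n<n^+$ be the regeneration levels closest to $n$, with $n^-=0$ if there is none below. Set $G_n=T_{n^+}-T_{n^-}$.

\begin{lemma}\label{crude}
There is $a=a(d)\ge3$ such that $\|G_n\|_q\le CL^a$ for all $n$.
\end{lemma}
\noindent{\bf Proof.} Let $t\ge CL^{8d}$ and $r=\lceil(\log t)/(10\lambda_1)\rceil$. If $\e$ is small, the following fails with probability at most $t^{-100q}$: for each $z\in B(t)$ and $s\ge0$, any defect containing $\{z+se_1,z+(s+1)e_1\}$ has at most $r+s/2$ edges. Assume that it holds.

Apply Lemma \ref{detour} along the upward ray from $z\in\K\cap B(t)$. Identify edges with their midpoints. We obtain an infinite open path from $z$ whose edges $e$ satisfy
\[
\Delta:=h(e)-h(z)+r+1\ge0,\qquad |e-z|\le3\Delta+r+2.
\]
The sum of $e^{-\lambda\Delta}$ over such pairs $(z,e)$, with either entry fixed, is at most $C(r+L)^d$. Let $f$ be supported in $\K\cap B(t)$, and write $c(e)$ for the conductance. The Cauchy--Schwarz inequality along the path gives
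\[
\pi(z)f(z)^2\le C(r+L)^db^{2r}\sum_ee^{-\lambda\Delta}c(e)|\nabla f(e)|^2 .
\]
Summing over $z$, we get $\sum\pi f^2\le t^{1/2}\sum c|\nabla f|^2$. The walk killed outside $B(t)$ thus has norm at most $1-t^{-1/2}$ on $\ell^2(\pi)$. So $P_0^\omega(X_t=y)\le Ce^{\lambda h(y)-\sqrt t}$, and
\[
\P^0\big(h(X_t)\le t^{1/4}\big)\le Ct^{-100q}.
\]

Let $\Theta$ be the last $t$ with $h(X_t)\le t^{1/4}$. Then $\|\Theta\|_{8q}\le CL^{8d}$. With probability at least $1/2$, the last visit to level $0$ occurs by time $t_0=CL^{8d}$. Summing over its time and place gives $\rho\ge ct_0^{-d-1}$.

The span of a failed attempt at level $0$ is at most $\Theta+1$, and the number of attempts is geometric with parameter $\rho$. Hence $\|H\|_{8q}\le Ct_0/\rho$. Also $T_H\le\Theta+H^4+1$. Finally, summing over the value of $n^-$ gives $\E^0G_n^q\le2\E^0T_H^{q+1}$. \qed

\medskip
We record two consequences. First, $T_n/n$ is bounded in $L^q$, so $\E^0T_n/n\to\tau<\infty$. Second, let $\mathcal A$ be an increasing event determined by the edges in $B(r)$. Then
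\begin{equation}\label{seen}
\P^0\big(\text{the configuration seen from }X_{T_n}\text{ is not in }\mathcal A\big)
\le Cr^{3d}\,\bP(\mathcal A^c)+C(L^a/r^2)^q .
\end{equation}
Indeed, let $m=(n-r)^+$. The second term bounds the probability that $T_n-T_m>r^3$. The first is a union bound over the points of level $n$ within distance $r^3$ of $X_{T_m}$. Given the past at time $T_m$, the edges near these points dominate $\bP$.

\subsection{Step 2: a local limit theorem for weak bias}

Let $W(e)$ be the total size of the defects that contain or are adjacent to $e$. Put $\delta=C_0\e+L^{-1/10}$, with $C_0$ large.

\begin{definition}
A configuration is good if:
\begin{enumerate}
\item in each connected set of at least $\log^2L$ edges, at least half are open;
\item the average of $W^q$ over each cube of side $\lceil L^{1/4}\rceil$ is at most $\delta$.
\end{enumerate}
A vertex $x$ is good if the configuration becomes good when all edges outside $x+B(L^3)$ are opened.
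\end{definition}

This is an increasing event. It fails with probability at most $Ce^{-c\log^2L}$. For (1), count connected sets. Under (1), $W$ is at most $C\log^2L$ and is determined within distance $C\log^2L$. Since $\bE W^q\le C\e$, Hoeffding's inequality then gives (2).

\begin{lemma}\label{llt}
Fix $K$, and let $n=\lfloor KL^2\rfloor$. As $(\e,\lambda)\to0$, uniformly over good $\omega$ with $0\in\K$, the following hold under $P_0^\omega$:
\begin{enumerate}
\item $\max_{k\le n}|F(k)|/L\to0$ in probability;
\item $(X_{\lfloor sL^2\rfloor}/L)_{s\le K}$ converges in law to Brownian motion with covariance $I/d$ and drift $e_1/d$;
\item the total variation distance between the law of $X_n$ and its law on the full lattice tends to zero.
\end{enumerate}
\end{lemma}
\noindent{\bf Proof.} We first treat the unbiased walk, and then change measure. Constants may depend on $K$.

\emph{The heat kernel.} For a finite connected $A\subset\K$, the Loomis--Whitney inequality gives $|\Gamma(A)|\ge|A|^{(d-1)/d}$. If $|A|\ge\log^4L$, half of these edges are open. So the isoperimetric profile of $\K$ at volume $s$ is at least $\phi(s)=c\min\{s^{-1/d},\log^{-4}L\}$. By \cite[Theorem 2]{MP}, the transition density of the lazy walk is at most $\eta$ after $1+\int_1^{4/\eta}4\,ds/(s\phi(s)^2)$ steps. Return probabilities at even times decrease, so the bound passes to the walk itself:
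\begin{equation}\label{heat}
P_x^\omega(X_k=y)\le Ck^{-d/2}\qquad\text{for }k\ge L^{1/3}.
\end{equation}

\emph{The drift as a divergence.} Let $\alpha(x)\in\mathbb R^d$ be the mean displacement of a step from $x$. On every line parallel to $e_l$, join consecutive vertices of $\K$ by a simple open path from Lemma \ref{detour}. The resulting unit flows add up to a flow without divergence. Subtract the unit flow on each open edge of $\K$ parallel to $e_l$. What remains is an antisymmetric function $g$ on the open edges, with
\[
|g|\le W,\qquad \sum_yg(x,y)=-\deg(x)\,\alpha_l(x).
\]

Run the walk on the subgraph $\K\cap B(r+1)$, started from its degree measure, and let $\bar g(x)$ be the mean of $g(x,\cdot)$. We use the forward and backward decomposition of \cite{LZ}. The terms $g(X_i,X_{i+1})-\bar g(X_i)$ are martingale differences. So are the terms $g(X_{i+1},X_i)-\bar g(X_{i+1})$, in reversed time. Their sum is $\alpha_l(X_i)+\alpha_l(X_{i+1})$ while the walk is in $B(r)$. By Burkholder's inequality, the maximum of either martingale over $k$ steps has $q$-th moment at most $Ck^{q/2}\delta r^d$ under this measure, provided that $r\ge L^{1/4}$.

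\emph{Chaining.} Let $A(k)=\sum_{i<k}\alpha(X_i)$. Fix $R$ large and $\eta$ small. Put $n_i=\lfloor4^{-i}n\rfloor$ and $r_i=2^{-i/2}RL$ for $0\le i\le I$, where $4^I\asymp L^{3/2}$. Then $n_I\asymp L^{1/2}$, which is much smaller than $r_I\asymp L^{5/8}$.

Consider the event that $X_{n_{i+1}}\in B(r_i)$, and that $A$ then moves by more than $\eta r_i$ before time $n_i$ and before the walk leaves $B(r_i)$. By (\ref{heat}) and the preceding bound, its probability is at most
\[
C\delta\eta^{-q}\big(r_i/\sqrt{n_i}\big)^{d-q}.
\]
Since $q>d$, the sum over $i$ tends to zero. By Azuma's inequality, with probability close to one for large $R$, we have $\max_{k\le n_i}|X_k-A(k)|\le r_i/2$ for every $i$. Outside the exceptional events, downward induction on $i$ shows that until time $n_i$ the walk stays in $B(r_i)$ and $|A|\le n_I+4\eta r_i$. Hence $\max_{k\le n}|A(k)|=o(L)$ in probability.

The vertices of $B(RL)$ that have a closed edge, or lie outside $\K$, form a proportion $O(\delta)$ of that box. Here we use that a defect of size $s$ encloses at most $Cs^d$ vertices. By (\ref{heat}), the time spent at vertices with a closed edge is $o(L^2)$ in probability. The martingale central limit theorem now gives convergence to Brownian motion with covariance $I/d$.

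\emph{Convergence in total variation.} Let
\[
f(y)=\big(P_0^\omega(X_n=y)+P_0^\omega(X_{n+1}=y)\big)/\deg(y)
\]
on $\K$, and $f=0$ elsewhere. By (\ref{heat}) and the spectral theorem, $f\le CL^{-d}$, and the sum of $|\nabla f|^2$ over open edges is at most $CL^{-d-2}$. Telescope along the paths constructed above. For $k\le L$, this gives
\[
\sum_{y\in B(RL)}|f(y+ke_l)-f(y)|\le Ck\sum_{\text{open }e\subset B(2RL)}(1+W(e))|\nabla f(e)|+C_R\delta\le C_R(k/L+\delta).
\]
So, in $\ell^1(B(RL))$, $f$ is close to its average over cubes of side a small multiple of $L$. These averages are determined by the Gaussian limit. On the parity class of $n$, we have $P_0^\omega(X_n=y)=\deg(y)f(y)$. This proves (3) for the unbiased walk.

\emph{Change of measure.} The biased and unbiased probabilities of a step from $x$ to $y$ have ratio $e^{\lambda(h(y)-h(x))}/\varphi(x)$, where $\varphi(x)$ normalizes. Let $\varphi_0$ be its value on the full lattice, and let $\iota(x)$ indicate that $x$ has a closed edge. Then
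\[
\log\varphi(x)=\log\varphi_0+\lambda\alpha_1(x)+O(\lambda^2)\iota(x),\qquad
\mu(x)-v_0=\alpha_1(x)+O(\lambda)\iota(x).
\]
Under the unbiased law, $\max_{k\le n}|F(k)|$ is thus $o(L)$ in probability, and the density of the biased law up to time $n$ is $e^{\lambda h(X_n)+o(1)}\varphi_0^{-n}$. Its limit is the Cameron--Martin density, which has mean one. So the densities are uniformly integrable, and all three assertions follow. \qed

\subsection{Proof of Lemma \ref{slabs}}

Fix a small $\lambda_0$, and first suppose that $\lambda\le\lambda_0$. Put $r=L^{2a+3}$. Call a vertex \emph{safe} if every vertex within distance $r$ of it is good. By (\ref{seen}), $X_{T_n}$ is safe except with probability $CL^{-aq}$.

A \emph{trial} runs the walk until its height has changed by $L$, or until $K_0L^2$ steps have passed. The limiting Brownian motion leaves $[-1,1]$ at the top with probability $1/(1+e^{-2})>4/5$. So, for suitable $K_0$, a trial from a good vertex gains $L$ levels with probability at least $3/4$. After a visit to a safe vertex, we may compare the trials begun in the next $r$ steps with a walk on $\Z$ that moves up with probability $3/4$. Moreover the walk stays above level $n$ after time $T_n+G_n$. Hence, for $k\le L$ and $m\ge1$,
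\begin{align}
\P^0\big(U_j>kK_0L^2\big)&\le Ce^{-ck}+CL^{-aq},\label{time}\\
\P^0\big(\text{the walk visits level }n-mL\text{ after }T_n\big)&\le3^{1-m}+CL^{-aq}.\label{back}
\end{align}

(1) Lemma \ref{crude} gives $\|U_j\|_8\le CL^{a+1}$. This suffices for $\lambda\ge\lambda_0$. For $\lambda\le\lambda_0$, use (\ref{time}), and apply the Cauchy--Schwarz inequality on $\{U_j>K_0L^3\}$. Burkholder's inequality then bounds $M_j$. Finally, $F_j=L-v_0U_j-M_j$ and $v_0\le C/L$.

(2) and (3) As $(\e,\lambda)\to0$, Lemma \ref{llt} and (\ref{time}) show that $F_j/L\to0$ in probability, uniformly in $j$. They also show that $U_j/L^2$ converges to a Brownian passage time. So $M_j/L=1-v_0U_j/L-F_j/L$ has a non-constant limit.

If instead $\lambda$ stays in a compact subset of $(0,\lambda_1]$ as $\e\to0$, apply (\ref{seen}) to the event that a large fixed box is fully open. With probability tending to one, the walk on $[T_{jL},T_{(j+1)L}]$ then agrees with the walk on the full lattice. For that walk $F_j=0$ and $M_j$ is not constant. Together with the moment bounds in (1), these two observations give (2) and (3).

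(4) Let $k=j-i-1$, which we may take large. Run two independent copies of the process until each reaches level $(i+1)L$. We will then couple them so that, given both pasts, each has its correct conditional law. Marking the second copy with a tilde, we have $\E[M_i\tilde F_j]=0$. By (1) and H\"older's inequality,
\[
|\E^0[M_iF_j]|\le CL^2\,\P(F_j\ne\tilde F_j)^{1/2}.
\]
It remains to make the last probability at most $Ck^{-4}$.

One coupling lets the copies make identical attempts, in identical environments ahead. Then $F_j=\tilde F_j$ if a regeneration level lies in $[(i+1)L,jL]$. By Lemma \ref{crude}, this fails with probability at most $C(L^a/k)^q$. That is enough if $\lambda\ge\lambda_0$ or $k\ge L^{2a}$.

In the remaining case, let $m=\lfloor\sqrt k\rfloor$, and use $m$ stages of $mL$ levels each. At the start of a stage, translate both walkers to the origin. Give them the same fresh environment in $\{h\ge0\}$. Run them to level $mL$, with a maximal coupling of their points of arrival. This coupling uses no edge inside $\{h\ge mL\}$. The stage \emph{succeeds} if the points agree.

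If both starting points are safe, the stage succeeds with probability at least $1/2$. Indeed, take $K$ large in Lemma \ref{llt}. With probability at least $4/5$, the walks can be made to meet at time $\lfloor KL^2\rfloor$, above level $3L$ and before either reaches level $mL$. By comparison of trials, they then reach level $mL$ together, before level $0$, with probability at least $8/9-o(1)$.

After a success, keep the environments ahead equal, and move the walks together. Then $F_j=\tilde F_j$ unless the first walk falls back by $mL$ levels. By (\ref{back}),
\[
\P(F_j\ne\tilde F_j)\le2^{-m}+Cm\big(3^{-m}+L^{-aq}\big)\le Ck^{-4},
\]
since $k<L^{2a}$ and $q\ge20$. \qed

\subsection{Completing the proof of Theorem \ref{main}}

\noindent{\bf Proof of Proposition \ref{bounded}.} Work on a compact interval of $\lambda$ on which one value of $L$ may be used. Write $T=T_{nL}$. Since $|M(T)|\le2T$ and $\E^0T^2$ is bounded on the interval, $\E^0T$ is absolutely continuous in $\lambda$, with derivative $\E^0[TM(T)]$.

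Multiply the identity $nL=M(T)+v_0T+F(T)$ by $M(T)$, and take expectations. As $M$ is a quenched martingale,
\[
-v_0\,\E^0[TM(T)]=\sum_{j<n}\E^0M_j^2+\sum_{i\le j<n}\E^0[M_iF_j].
\]
By Lemma \ref{slabs}, the first sum is at least $cnL^2$. The second is at most
\[
CnL^2\sum_{k\ge0}\min\{o(1),(1+k)^{-2}\}=o(1)\,nL^2
\]
in absolute value, as $\e\to0$, uniformly in $\lambda$ and $n$. For small $\e$, the derivative of $\E^0T/(nL)$ is therefore at most $-cL/(2v_0)$. Integrate and let $n\to\infty$. We find that $\tau$ is strictly decreasing on each such interval, and hence on $(0,\lambda_1]$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} Enlarge $b_1$ so that the term $O(b^{-2})$ in Theorem \ref{expansion} is at most $D/(4b)$ in absolute value. Set $\lambda_1=\log b_1$, and take $\e$ small. By Proposition \ref{bounded}, $v$ is strictly increasing on $(0,\lambda_1]$.

Hypothesis \ref{strong} holds on $[\lambda_1,\lambda_\Phi+1/2]$. By Theorem \ref{expansion} and Proposition \ref{mass}, $v$ is positive on this interval exactly when $\lambda<\lambda_\Phi$. So $\lambda_c=\lambda_\Phi$, and $v=0$ on $[\lambda_c,\infty)$. Put $u=\lambda_c-\lambda$.

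If $\lambda\ge\lambda_1$ and $u\ge\e^{2/5}$, then $\Phi+\Phi'\le C\e^{1/5}/b$. Hence $\tau'<0$.

If $0<u\le\e^{2/5}$, then $b^{-1}\sim\e^{d-1}$, and uniformly in $u$,
\[
\tau'=\e^{d-1}\Big(-D+o(1)+(1+o(1))\frac{\e}{Du^2}\Big),\qquad
\tau''\ge\e^{d-1}\Big(\frac{\e}{Du^3}-C\Big)>0 .
\]
Thus $\tau'$ has exactly one zero $\lambda_*$ in $[\lambda_1,\lambda_c)$. It is negative before $\lambda_*$ and positive after, and $\lambda_c-\lambda_*\sim\sqrt\e/D$.

Finally, the first formula of Theorem \ref{expansion} gives $\tau\sim1+\e^d/(Du)$ for $u\le\e^{2/5}$. For $\e^{2/5}\le u\le1$, both sides tend to one. This is (\ref{profile}). \qed

\end{document}
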